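\documentclass{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremmain}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sing}{\operatorname{Sing}}

\title{Whitney Stratifications for Non-Dicritical Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32S65 (32S60, 32S15)}
\keywords{Singular foliation, stratification, Thom condition, topological triviality, logarithmic forms, residues}
\begin{document}
\begin{abstract}
A non-dicritical holomorphic foliation of codimension one is locally a topological product along the strata of a suitable Whitney stratification, in any ambient dimension. In the absence of saddle-nodes, any Whitney stratification of its invariant hypersurfaces has this property.
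\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We prove here Thom's isotopy theorem for non-dicritical singular holomorphic foliations of codimension one, in any ambient dimension $n$. For $n\leq 3$, it follows from results of J.-F. Mattei \cite{Mat} and of F. Cano and J.-F. Mattei \cite{Can-M}. Our main statement is Theorem \ref{teo:main}, which reads:

\begin{theoremmain}
Let $\mathcal F$ be a holomorphic foliation of codimension one on a complex manifold, non-dicritical outside a closed discrete set. Then $\Sing(\mathcal F)$ has a Whitney stratification such that $\mathcal F$ is locally topologically trivial along each stratum.

If $\mathcal F$ is a germ of generalized hypersurface, it is locally topologically trivial along the strata of any Whitney stratification of the union of its invariant hypersurfaces.
\end{theoremmain}

Triviality along a stratum $Y$ means that, near each point of $Y$, a homeomorphism sends $\mathcal F$ to the cylinder over its restriction to a transverse slice. A \emph{generalized hypersurface} is a non-dicritical foliation without hidden saddle-nodes. One cannot ask for a holomorphic trivialization, as the levels of $xy(x-y)(x-(2+t)y)$ show. Nor can one drop the non-dicriticalness: the foliation by the levels of $t+y^2/x^2$ is not topologically trivial along its singular line at any point (Example \ref{ex:dicritical}).

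For analytic sets, stratifications with this property were given by Whitney and Thom \cite{Whi,Tho}. For the levels of a holomorphic function $f$, one also needs to control the limits of the tangent hyperplanes to the levels. Hironaka \cite{Hir2} proved the existence of stratifications with Thom's condition $(a_f)$, and Henry, Merle and Sabbah \cite{Hen-M-S} did so for the strict condition $(w_f)$. Later, Parusi\'nski \cite{Par} and Brian\c con, Maisonobe and Merle \cite{Bri-M-M} showed that every Whitney stratification of $f=0$ satisfies $(w_f)$.

A foliation has in general no first integral, and its leaves may be locally dense. The known results on its structure along the singular locus are of three kinds:
\begin{itemize}
\item Holomorphic triviality along non-vanishing tangent vector fields. The basic case is Kupka's phenomenon \cite{Kup}; see \cite{Yos} for the general one.
\item Topological triviality outside a set of codimension three. A non-dicritical foliation has equireduction outside such a set \cite{Can-M}, and equisingular unfoldings of plane foliations are topologically trivial \cite{Mat}.
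\item Criteria for topological triviality, where a regularity condition along the stratum is taken as a hypothesis. See Kabila \cite{Kab} and Yoshizaki \cite{Yos}.
\end{itemize}
As far as we know, the existence of a trivializing stratification was open for $n\geq 4$, where strata of positive dimension and codimension at least three appear.

The condition we work with is the obvious analogue of $(w_f)$. Take coordinates $(t,x)$ with $Y=(x=0)$ and write a generator of $\mathcal F$ as $\omega=\omega_t\cdot dt+\omega_x\cdot dx$. Then:
\begin{quote}
The foliation satisfies the \emph{strict Thom condition} along $Y$ when, locally, $|\omega_t|\leq C|x|\,|\omega|$.
\end{quote}
Once it holds along all the strata, Verdier's rugose vector fields \cite{Ver} give the trivialization. The problem is thus to establish this inequality, and we do it by means of residues.

In the general non-dicritical case, a two-dimensional test shows that, along a divisor lying over $Y$, the residual coefficient of $\omega$ has the lowest order. This yields the inequality at the general point of $Y$.

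For a generalized hypersurface we have more information. Let $f=0$ be a reduced equation of its invariant hypersurfaces. By results of F. Cano and N. Corral \cite{Can-Co}, the form $\omega/f$ remains logarithmic after reduction of singularities, and its residues have no non-negative resonance. The same is true for $df/f$. We prove that any two forms with this property have the same limits of tangent hyperplanes, and that these limits decide the strict Thom condition. Hence the condition holds for $\omega$ exactly where it holds for $df$.

We obtain two further results. The ideals of coefficients of $\omega$ and of $df$ have the same exceptional cycle (Theorem \ref{teo:cycles}); for $n=2$, this is the equality of Milnor numbers of Camacho, Lins Neto and Sad \cite{Cam-LN-S}. Moreover, the pull-backs of a non-dicritical foliation by polynomial map germs of bounded degree have finitely many topological types (Theorem \ref{teo:finite}). This is a version for foliations of Fukuda's finiteness theorem \cite{Fuk}.

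Section \ref{sec:forms} contains the basic definitions and the two-dimensional test. We build the stratification in Section \ref{sec:thom} and the trivialization in Section \ref{sec:trivial}. Generalized hypersurfaces are treated in Section \ref{sec:gh}. In Section \ref{sec:main} we prove the main theorem and the finiteness statement, and we give two examples that show the role of the hypotheses. The facts we need on rugose vector fields are proved in the Appendix. Throughout, we use the desingularization theorems for complex analytic spaces and ideals \cite{Aro-H-V}.

\section{Non-Dicritical Forms}
\label{sec:forms}
Let $M$ be a connected complex manifold of dimension $n$. By an \emph{integrable form} on $M$ we mean a holomorphic $1$-form $\omega\not\equiv 0$, with values in a line bundle, such that $\omega\wedge d\omega=0$. In local arguments we trivialize the bundle. We denote by $Z=Z(\omega)$ the set of zeros of $\omega$. The \emph{leaves} of $\omega$ are those of the non-singular foliation that it defines on $M\setminus Z$. A \emph{topological equivalence} between two integrable forms is a homeomorphism that matches their sets of zeros and their leaves.

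A singular foliation $\mathcal F$ of codimension one is given by an integrable form with $\operatorname{codim}Z\geq 2$, and then $Z=\Sing(\mathcal F)$. We allow zeros of codimension one in order to take pull-backs freely.

An \emph{arc} is a holomorphic germ $\gamma:(\CC,0)\to M$. A closed analytic subset $X\subset M$ is \emph{invariant} if $\gamma^*\omega=0$ for every arc $\gamma$ contained in $X$. The set $Z$ is invariant, and so are finite unions and analytic subsets of invariant sets. An invariant set is nowhere dense.

We use the definition of dicriticalness in \cite{Can-RV-S}, written in terms of forms:
\begin{definition}
\label{def:nd}
The form $\omega$ is \emph{dicritical at $p\in M$} if there is a holomorphic germ $\phi:(\CC^2,0)\to(M,p)$ such that
$$
\phi^*\omega=h(u,v)\,du,\qquad h\not\equiv0,\qquad h(u,0)\equiv 0.
$$
It is \emph{non-dicritical} on a set if it is dicritical at no point of that set.
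\end{definition}

\begin{remark}
\label{rk:pullback}
A foliation in dimension two is non-dicritical at $p$ if and only if it has finitely many invariant branches at $p$. A form $df$ is always non-dicritical, since $h$ then depends only on $u$. It is immediate from the definition that a non-zero pull-back of a non-dicritical form is non-dicritical.
\end{remark}

\begin{lemma}
\label{lema:test}
Let $\psi:\Delta\to M$ be a holomorphic map from a polydisc with coordinates $(u_1,\ldots,u_m,z)$ and put $E=(z=0)$. Assume that $\psi(E)$ is contained in an invariant set and that $\omega$ is non-dicritical on $\psi(E)$. Write
$$
\psi^*\omega=A\frac{dz}{z}+\sum_{j=1}^mB_j\,du_j .
$$
Then $\ord_EB_j\geq\ord_EA$, for $j=1,\ldots,m$.
\end{lemma}
\begin{proof}
Suppose that $k=\ord_EB_1<\ord_EA$. By invariance $B_1$ vanishes on $E$, so $k\geq1$. Choose $q\in E$ where $b=B_1/z^k$ does not vanish, and restrict $\psi^*\omega$ to the $(u_1,z)$-plane through $q$. We get
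$$
z^k(b\,du_1+c\,dz),
$$
where $c=A/z^{k+1}$ is holomorphic. The form in parentheses is non-singular and transverse to $z=0$. Hence it equals $g\,du$, where $g$ is a unit and $(u,z)$ are coordinates centered at $q$. Taking $h=z^kg$, we see that $\omega$ is dicritical at $\psi(q)$, a contradiction.
\end{proof}

\section{The Strict Thom Condition}
\label{sec:thom}
Let $Y\subset M$ be a locally closed submanifold of dimension $d$ and codimension $c$. Coordinates $(t,x)\in\CC^d\times\CC^c$ centered at $p\in Y$ are \emph{adapted} if $Y=(x=0)$. We write $\omega=\omega_t\cdot dt+\omega_x\cdot dx$, where $\omega_t$ and $\omega_x$ are vectors of holomorphic functions.

\begin{definition}
The condition $(w_\omega)$ holds along $Y$ at $p$ if there is $C>0$ such that
\begin{equation}
\label{eq:w}
|\omega_t|\leq C|x|\,|\omega|
\end{equation}
on a neighborhood of $p$ in $M$.
\end{definition}

The distance from a vector $e$ to $\ker\omega$ is $|\omega(e)|/|\omega|$. Thus the condition says that the angle between $Y$ and the leaf through a point is at most of the order of the distance from that point to $Y$. It depends neither on the coordinates nor on the trivialization of the bundle. For $\omega=df$ and $Y\subset(f=0)$, it is the classical condition $(w_f)$.

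\begin{remark}
\label{rk:slices}
Inequality \eqref{eq:w} implies that $\omega_t=0$ on $Y$ and that $|\omega_x|\geq|\omega|/2$ near $p$. In particular, near $p$, the restriction of $\omega$ to a slice $t=\text{const}$ vanishes only at the points of $Z$.
\end{remark}

\subsection{General Points of an Invariant Set}
The next proof follows the scheme of the classical ones for functions \cite{Hir2,Hen-M-S}, with Lemma \ref{lema:test} in place of the differentiation of $f$ along an exceptional divisor.

\begin{proposition}
\label{pro:generic}
Assume that $\omega$ is non-dicritical outside a closed discrete set, and let $Y\subset M$ be an irreducible invariant set. There is a closed analytic subset $Y'\subsetneq Y$, containing $\Sing(Y)$, such that $(w_\omega)$ holds along $Y$ at every point of $Y\setminus Y'$.
\end{proposition}
\begin{proof}
There is nothing to prove if $Y$ is a point, so assume that $d=\dim Y\geq1$. Let $Y'$ be the union of $\Sing(Y)$ and the set of non-singular points of $Y$ where $(w_\omega)$ fails.

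Let us see first that $Y'$ is analytic. We work in a small open set $U$, where the ideal $I$ of $Y$ has generators $g_1,\ldots,g_m$. Let $\mathfrak a$ be the ideal of coefficients of $\omega$, and let $\mathfrak b$ be the ideal generated by the coefficients of all the forms $\omega\wedge dg_{i_1}\wedge\cdots\wedge dg_{i_c}$. In adapted coordinates at a non-singular point of $Y$, we have
$$
\omega\wedge dg_{i_1}\wedge\cdots\wedge dg_{i_c}
=J_{i_1\ldots i_c}\,(\omega_t\cdot dt)\wedge dx_1\wedge\cdots\wedge dx_c+O(|x|\,|\omega|),
$$
where $J_{i_1\ldots i_c}$ is the Jacobian with respect to $x$. One of these Jacobians is a unit. Hence, at such a point, $(w_\omega)$ is equivalent to a local inequality
\begin{equation}
\label{eq:ideals}
|\mathfrak b|\leq C\,|I|\,|\mathfrak a|,
\end{equation}
where the norm of an ideal is that of a system of generators.

Take a proper modification $\pi:N\to U$, with $N$ non-singular, such that $I\mathcal O_N$ and $\mathfrak a\mathcal O_N$ are invertible. Let $P\subset N$ be the polar hypersurface of the fractional ideal $\mathfrak b\,(I\mathfrak a\mathcal O_N)^{-1}$. By properness and Riemann's extension theorem, \eqref{eq:ideals} fails exactly at the points of the analytic set $\pi(P)$. Thus, in $U$, the set $Y'$ is the union of $\Sing(Y)$ and $Y\cap\pi(P)$. It is therefore analytic.

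Suppose now that $Y'=Y$. Choose $U$ with adapted coordinates and such that $\omega$ is non-dicritical on $U$. Take $x_1,\ldots,x_c$ as generators of $I$, so that $\mathfrak b$ is generated by the components of $\omega_t$. Since $\mathfrak b\subset\mathfrak a$, we have $\pi(P)\subset Y$, and hence $\pi(P)=Y\cap U$. By Sard's theorem, there is an irreducible component $E$ of $P$ such that $E\to Y$ is a submersion at some non-singular point of $E$. At that point there are coordinates $(u_1,\ldots,u_{n-1},z)$ on $N$ with
$$
E=(z=0),\qquad u_j=t_j\circ\pi,\quad j=1,\ldots,d.
$$
Put $k=\ord_EI$ and $\ell=\ord_E\mathfrak a$. Each $x_i\circ\pi$ is divisible by $z^k$. Hence the coefficients of $\pi^*(\omega_x\cdot dx)$ in the basis $dz/z,du_1,\ldots,du_{n-1}$ are divisible by $z^{k+\ell}$. With the notation of Lemma \ref{lema:test}, this gives
$$
\ord_EA\geq k+\ell,\qquad \ord_E(B_j-\omega_{t_j}\circ\pi)\geq k+\ell,\quad j=1,\ldots,d.
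$$
By that lemma, $\ord_EB_j\geq k+\ell$. Therefore $\ord_E\mathfrak b\geq k+\ell$, which contradicts $E\subset P$.
\end{proof}

\subsection{Existence of Stratifications}
A \emph{stratification} of a nowhere dense closed analytic set $X\subset M$ is a filtration
$$
X=X_{n-1}\supset\cdots\supset X_0\supset X_{-1}=\emptyset
$$
by closed analytic sets such that each $X_d\setminus X_{d-1}$ is either empty or non-singular of pure dimension $d$. The \emph{strata} are the connected components of these differences. They form a locally finite family.

By a theorem of Teissier \cite[Chapter V]{Tei}, the Whitney conditions for such a stratification are equivalent to Verdier's condition $(w)$, which is the following one. For any two strata $Y,Y_1$ with $\dim Y<\dim Y_1$ and adapted coordinates at any $p\in Y$, there is $C>0$ such that
\begin{equation}
\label{eq:verdier}
\operatorname{dist}(e,T_qY_1)\leq C|x(q)|\,|e|,
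\end{equation}
for all $e\in\CC^d\times\{0\}$ and all $q\in Y_1$ near $p$.

\begin{definition}
Assume that $Z\subset X$. A \emph{strict Thom stratification of $X$ for $\omega$} is a Whitney stratification such that $Z$ is a union of strata and $(w_\omega)$ holds along every stratum, at all its points.
\end{definition}

\begin{theorem}
\label{teo:existence}
Assume that $\omega$ is non-dicritical outside a closed discrete set. Let $X$ be an invariant set containing $Z$ and let $A\subset X$ be a closed analytic subset. There is a strict Thom stratification of $X$ for $\omega$ such that $A$ is a union of strata.
\end{theorem}
\begin{proof}
We proceed by descending induction. Given $X_d$, of dimension at most $d$, let $X_{d-1}$ be the union of $\Sing(X_d)$, the irreducible components of $X_d$ of dimension less than $d$, and the following subsets of each $d$-dimensional irreducible component $Y$:
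\begin{enumerate}
\item The set $Y'$ of Proposition \ref{pro:generic}.
\item The set $Y\cap Z$ if $Y\not\subset Z$, and the set $Y\cap A$ if $Y\not\subset A$.
\item A nowhere dense closed analytic subset of $Y$ outside which the strata already constructed satisfy the Whitney conditions along $Y$. It exists by \cite{Whi}; see also \cite[Chapter VI]{Tei}.
\end{enumerate}
This is a locally finite union of closed analytic sets of dimension less than $d$. The resulting stratification has the required properties.
\end{proof}

\section{Topological Triviality}
\label{sec:trivial}
\begin{definition}
\label{def:trivial}
The form $\omega$ is \emph{topologically trivial along $Y$ at $p$} if there are adapted coordinates, an open neighborhood $\Sigma$ of $p$ in the slice $t=0$, an open cube $Q\subset\CC^d=\mathbb R^{2d}$ centered at the origin, and a homeomorphism
$$
H:Q\times\Sigma\to U
$$
onto an open neighborhood of $p$, with the following properties:
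\begin{enumerate}
\item $H$ preserves the coordinate $t$, and it is the identity on $Q\times\{0\}$ and on $\{0\}\times\Sigma$.
\item $H(Q\times Z(\omega|_\Sigma))=Z\cap U$.
\item The leaves of $\omega|_U$ are the sets $H(Q\times L)$, where $L$ is a leaf of $\omega|_\Sigma$.
\end{enumerate}
It is \emph{locally topologically trivial along $Y$} when this holds at every $p\in Y$.
\end{definition}

\begin{proposition}
\label{pro:isotopy}
The form $\omega$ is locally topologically trivial along each stratum $Y$ of a strict Thom stratification. Any adapted coordinates may be used. Moreover, each $H(t,\cdot)$ is a topological equivalence between the restrictions of $\omega$ to $\Sigma$ and to $H(\{t\}\times\Sigma)$.
\end{proposition}
\begin{proof}
Let $e_1,\ldots,e_{2d}$ be the standard real basis of $\CC^d$, with real coordinates $s_1,\ldots,s_{2d}$. Lemmas \ref{lema:lift} and \ref{lema:flow} in the Appendix give continuous vector fields $v_j$ near $p$ with $dt(v_j)=e_j$ and $v_j=e_j$ on $Y$. They have continuous flows $G^j_s$ that preserve the strata. They also satisfy $\omega(v_j)=0$: outside $X$ this holds by construction, and on $X$ it follows from Remark \ref{rk:slices}. For $Q$ and $\Sigma$ small enough, put
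$$
H(t,x)=G^{2d}_{s_{2d}}\circ\cdots\circ G^1_{s_1}(0,x),\qquad t=\sum_js_je_j.
$$
This map is continuous and preserves $t$. It is injective, since the flows can be run backwards. Hence it is a homeomorphism onto an open set $U$. Property (1) is clear. Property (2) follows from Remark \ref{rk:slices}, because $Z$ is a union of strata.

The broken trajectory from $(0,x)$ to $H(t,x)$ stays in $U$. If $(0,x)\notin Z$, it is a piecewise $C^1$ path tangent to the foliation. Thus, for each leaf $L$ of $\omega|_\Sigma$, the set $H(Q\times L)$ is contained in one leaf $L'$ of $\omega|_U$.

For the converse, note that the path components of the intersection of $L'$ with a slice are leaves of the restriction of $\omega$ to that slice. Indeed, the slice is transverse to the foliation. A local first integral takes only countably many values on $L'$, so it is locally constant along any continuous path in $L'$. Now let $R:U\to\Sigma$ be the second component of $H^{-1}$. The set $R(L')$ is path connected, it lies in $L'\cap\Sigma$ and it contains $L$. Hence $R(L')=L$ and $L'=H(Q\times L)$. This proves (3). The last assertion follows, since $L'$ meets each slice in the path connected set $H(\{t\}\times L)$.
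\end{proof}

\section{Generalized Hypersurfaces and Their Invariant Hypersurfaces}
\label{sec:gh}
A germ of foliation $\mathcal F$ on $(\CC^n,0)$ is a \emph{generalized hypersurface} if it is non-dicritical at the origin and there is no $\phi:(\CC^2,0)\to(\CC^n,0)$ such that $\phi^*\mathcal F$ is a saddle-node. In this section we fix such a germ and a generator $\omega$ whose coefficients have no common factor.

\subsection{Non-Resonant Logarithmic Forms}
We need the following known result. The assertions on the form $\omega/f$ are taken from \cite[Proposition 11 and Subsection 6.1]{Can-Co}. For the reduction of singularities, see \cite{Fer-M,Can-M-RV} and \cite[Proposition 7]{Can-Co}.

\begin{proposition}
\label{pro:known}
The union $S$ of the invariant hypersurfaces of $\mathcal F$ is a non-empty germ of hypersurface. Let $f=0$ be a reduced equation of $S$. There is an embedded reduction of singularities $\pi:N\to(\CC^n,0)$ of $S$, which is an isomorphism outside $S$, with the following property. At each $q\in\pi^{-1}(0)$ there are centered coordinates such that $\pi^{-1}(S)=(z_1\cdots z_k=0)$ and
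\begin{equation}
\label{eq:simple}
\pi^*(\omega/f)=g\sum_{i=1}^kb_i(z_1,\ldots,z_k)\frac{dz_i}{z_i},
\end{equation}
where $g$ is a unit and $\sum_im_ib_i(0)\neq0$ for all $\mathbf m\in\mathbb Z_{\geq0}^k\setminus\{\mathbf 0\}$.
\end{proposition}

We take representatives over a small polydisc $U$.

\begin{definition}
Let $\alpha$ be a meromorphic $1$-form on $U$ such that $f\alpha$ is holomorphic and has no zeros outside $S$. We call it \emph{non-resonant} if at every $q\in\pi^{-1}(S)$, in centered coordinates with $\pi^{-1}(S)=(z_1\cdots z_k=0)$, we have
$$
\pi^*\alpha=\sum_{i=1}^ka_i\frac{dz_i}{z_i}+(\text{holomorphic form}),
$$
where the $a_i$ are holomorphic and $\sum_im_ia_i(q)\neq0$ for all $\mathbf m\in\mathbb Z_{\geq0}^k\setminus\{\mathbf 0\}$.
\end{definition}

\begin{lemma}
\label{lema:residues}
A non-resonant form $\alpha$ has the following properties:
\begin{enumerate}
\item $|\alpha|$ tends to infinity at every point of $S$.
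\item If $\gamma$ is an arc with $\gamma(0)\in S$, not contained in $S$, then $\gamma^*\alpha$ has a pole of order exactly one.
\item Let $V$ be a connected manifold and $\tilde\psi:V\to N$ a holomorphic map. Put $\psi=\pi\circ\tilde\psi$ and assume that $\psi^{-1}(S)\neq V$. Let $E\subset\psi^{-1}(S)$ be a connected non-singular hypersurface, with local equation $w=0$. Near a general point of $E$ we have
$$
\psi^*\alpha=\rho\frac{dw}{w}+(\text{holomorphic form}),
$$
with $\rho$ holomorphic. The residue $\rho|_E$ extends to a holomorphic function without zeros on $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Near $q\in\pi^{-1}(S)$, the coefficient of $dz_1$ in $\pi^*\alpha$ tends to infinity, and it is bounded by a constant multiple of $|\alpha|\circ\pi$. Since $\pi$ is proper, we get (1).

For (3), take any $y\in E$ and use the coordinates at $q=\tilde\psi(y)$. Write $z_i\circ\tilde\psi=w^{m_i}g_i$ for $i\leq k$, where $g_i$ does not vanish identically on $E$. We have $\mathbf m\neq\mathbf0$. Outside the zeros of the $g_i$, the form $\psi^*\alpha$ is as stated, with $\rho=\sum_im_i(a_i\circ\tilde\psi)$. This function is holomorphic and non-zero at $y$.

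Statement (2) is a particular case of (3), since $\gamma$ lifts to $N$.
\end{proof}

\begin{lemma}
\label{lema:nonresonant}
If $U$ is small enough, the forms $\omega/f$ and $df/f$ are non-resonant and $Z=\Sing(S)$.
\end{lemma}
\begin{proof}
The form $df$ has no zeros outside $S$ near the origin, and the residues of $\pi^*(df/f)$ are positive integers. Hence $df/f$ is non-resonant.

For $\omega/f$, we may assume that $\pi^{-1}(U)$ is covered by polydiscs where \eqref{eq:simple} holds and where $g$ and the $b_i$ do not vanish. Then $\omega$ has no zeros outside $S$. For distinct $i,j,\ell\leq k$, the integrability condition gives
$$
b_j\,z_\ell\frac{\partial b_i}{\partial z_\ell}-b_i\,z_\ell\frac{\partial b_j}{\partial z_\ell}=0\quad\text{on }z_i=z_j=0.
$$
Thus $b_i/b_j$ is constant on $z_i=z_j=0$. At any point of the polydisc, the residues along the components of $\pi^{-1}(S)$ through that point are therefore a non-zero multiple of the corresponding $b_i(0)$. They have no non-negative resonance.

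Finally, Lemma \ref{lema:residues}(2), applied to a transverse arc, shows that $\omega$ does not vanish at the non-singular points of $S$. Conversely, at a point of $S$ where $\omega\neq0$, the invariant hypersurface $S$ is locally a plaque, so it is non-singular.
\end{proof}

\begin{remark}
\label{rk:tools}
We shall use twice the following three facts.
\begin{enumerate}
\item[a)] Let $W$ be an irreducible analytic space with a holomorphic map to $U$ whose image is not in $S$. Let $D\subset W$ be an irreducible hypersurface lying over $S$. By desingularization, there is a proper modification $V\to W$, with $V$ non-singular, such that $V\to U$ factors through $N$ and some connected non-singular hypersurface $E\subset V$ maps onto $D$. We call $(V,E)$ a \emph{model} of $(W,D)$.
\item[b)] If a holomorphic function $h$ vanishes on $E=(w=0)$, then the product of $h$ with a form $\rho\,dw/w+(\text{holomorphic form})$ is holomorphic, and its pull-back to $E$ is zero.
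\item[c)] If the Liouville form of $T^*\CC^n$ vanishes on the non-singular part of an analytic set, this set is isotropic. Hence its dimension is at most $n$.
\end{enumerate}
\end{remark}

\subsection{Limits of Tangent Hyperplanes}
Given a non-resonant form $\alpha$, let $W_\alpha$ be the closure in $T^*U\times\CC$ of
$$
\{(q,a\alpha(q),a);\ q\in U\setminus S,\ a\in\CC\}.
$$
It is an irreducible analytic set of dimension $n+1$, being the closure of the graph of a meromorphic map. We put
$$
\Lambda_\alpha=\{(q,\zeta)\in T^*U;\ (q,\zeta,0)\in W_\alpha\}.
$$
By Lemma \ref{lema:residues}(1), the non-zero covectors of $\Lambda_\alpha$ are the equations of the limits of $\ker\alpha$ at the points of $S$. For $\alpha=df/f$, this construction is classical in the theory of characteristic cycles; see \cite{Gin,Bri-M-M}.

In order to compare two non-resonant forms $\alpha$ and $\beta$, we consider the closure $W$ in $T^*U\times\CC^2$ of
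$$
\{(q,a\alpha(q)+b\beta(q),a,b);\ q\in U\setminus S,\ (a,b)\in\CC^2\}.
$$
It is an irreducible analytic set of dimension $n+2$.

\begin{lemma}
\label{lema:pencil}
Let $D$ be an irreducible component of $W\cap(f=0)$. Neither $a$ nor $b$ vanishes identically on $D$, and $b/a$ is a unit on the normalization of $D$.
\end{lemma}
\begin{proof}
Take a model $(V,E)$ of $(W,D)$. On $V$, the Liouville form $\theta$ of $T^*U$ satisfies
$$
\theta=a\alpha+b\beta.
$$
Since $\theta$ is holomorphic, the residues $\rho_\alpha,\rho_\beta$ given by Lemma \ref{lema:residues}(3) satisfy
\begin{equation}
\label{eq:residue}
a\rho_\alpha+b\rho_\beta=0\quad\text{on }E.
\end{equation}
These residues have no zeros. Hence, if one of $a,b$ vanishes identically on $E$, both do. In that case $D\subset T^*U\times\{(0,0)\}$, and $\theta$ pulls back to zero on $E$, by Remark \ref{rk:tools}\,b). Thus $D$ is isotropic, which is impossible because $\dim D=n+1$.

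It follows that $b/a=-\rho_\alpha/\rho_\beta$ is holomorphic and without zeros on $E$. As $E\to D$ is proper and surjective, both $b/a$ and $a/b$ are locally bounded on $D$. This gives the last assertion.
\end{proof}

\begin{proposition}
\label{pro:limits}
We have $W\cap(b=0)=W_\alpha$ and $W\cap(a=0)=W_\beta$. In particular, $\Lambda_\alpha=\Lambda_\beta$.
\end{proposition}
\begin{proof}
The set $W\cap(b=0)$ has pure dimension $n+1$. By Lemma \ref{lema:pencil}, none of its components lies in $f=0$. It is therefore the closure of its part over $U\setminus S$, which is $W_\alpha$. The same argument applies to $a=0$. Then both $\Lambda_\alpha$ and $\Lambda_\beta$ are equal to $W\cap(a=b=0)$.
\end{proof}

\subsection{The Strict Thom Condition in Terms of Limits}
The condition $(w_\omega)$ concerns the rate at which the tangent hyperplanes converge. We show now that, for non-resonant forms, it can be read on their limits. We use the deformation to the normal cone of the stratum, which is a standard tool in the case of functions.

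\begin{proposition}
\label{pro:criterion}
Let $\alpha$ be non-resonant, let $Y\subset S$ be a submanifold, and take adapted coordinates $(t,x)$ at $p\in Y$. Write covectors as $\tau\cdot dt+\xi\cdot dx$. The following statements are equivalent:
\begin{enumerate}
\item The condition $(w_{f\alpha})$ holds along $Y$ at $p$.
\item There is $C>0$ such that $|\tau|\leq C|x|(|\tau|+|\xi|)$ for all $(t,x,\tau,\xi)\in\Lambda_\alpha$ with $(t,x)$ near $p$.
\end{enumerate}
\end{proposition}
\begin{proof}
Statement (1) implies (2) by passing to the limit. Assume that (2) holds and (1) does not. We replace $U$ by a small polydisc centered at $p$.

Consider the map $\Phi(s,t,y)=(t,sy)$, where $s\in\CC$ and $y\in\CC^c$. The open set $\Omega=\Phi^{-1}(U)$ is connected, and $\Phi$ sends $s=0$ into $Y\subset S$. Let $\widehat W\subset\Omega\times\CC^d\times\CC^c\times\CC$ be the closure of the set of points $(s,t,y,\tau,\xi,a)$ such that
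$$
(t,sy)\notin S,\qquad \tau=a\,\alpha_t(t,sy),\qquad \xi=as\,\alpha_x(t,sy).
$$
It is an irreducible analytic set of dimension $n+2$. When $s\neq0$, a point belongs to $\widehat W$ if and only if $(t,sy,\tau,\xi/s,a)\in W_\alpha$. Putting $\theta=\tau\cdot dt+\xi\cdot dy$, we have on $\widehat W$ the identity
\begin{equation}
\label{eq:liouville}
\theta+(\xi\cdot y)\frac{ds}{s}=a\,\Phi^*\alpha.
\end{equation}

We claim that no irreducible component $D$ of $\widehat W\cap(a=0)$ is contained in $s=0$. Otherwise, take a model $(V,E)$ of $(\widehat W,D)$ and work near a general point of $E$. By Lemma \ref{lema:residues}(3) and Remark \ref{rk:tools}\,b), the right-hand side of \eqref{eq:liouville} is holomorphic and pulls back to zero on $E$. Since $\theta$ is holomorphic and $ds/s$ has a non-zero residue along $E$, the function $\xi\cdot y$ vanishes on $E$. Then $(\xi\cdot y)\,ds/s$ also pulls back to zero on $E$, and so does $\theta$. Now $D$ lies in $s=a=0$, which is an open subset of $T^*\CC^n$ with Liouville form $\theta$. Hence $\dim D\leq n$, whereas $\dim D=n+1$. The claim is proved.

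Next, we find a special point of $\widehat W$. Since (1) fails, the valuative criterion for integral dependence \cite{Lej-T} gives an arc $\gamma(r)=(t(r),x(r))$, with $\gamma(0)=p$, along which
$$
\ord(f\alpha_t)<\ord x+\ord(f\alpha).
$$
Here the order of a vector is the least order of its components. The inequality persists if we perturb $\gamma$ at a high enough order, so we may assume that $\gamma$ is not contained in $S$. Then $\mu=\ord\alpha_t$ and $\kappa=\ord x\geq1$ are finite, and
\begin{equation}
\label{eq:orders}
\mu<\kappa+\ord\alpha_x.
\end{equation}
It follows that $\gamma^*\alpha=(\alpha_t\cdot t'+\alpha_x\cdot x')\,dr$ has order at least $\mu$. By Lemma \ref{lema:residues}(2), we get $\mu\leq-1$. We lift $\gamma$ to $\widehat W$ by putting
$$
s=r^\kappa,\qquad y=x(r)/r^\kappa,\qquad a=r^{-\mu}.
$$
In view of \eqref{eq:orders}, when $r\to0$ this lift tends to a point
$$
P=(0,0,y_0,\tau_0,0,0)\in\widehat W,\qquad\tau_0\neq0.
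$$

By the claim, $P$ is a limit of points $(s,t,y,\tau,\xi,0)\in\widehat W$ with $s\neq0$. For these points we have $(t,sy,\tau,\xi/s)\in\Lambda_\alpha$, and (2) gives
$$
|\tau|\leq C|y|\,(|s||\tau|+|\xi|).
$$
The right-hand side tends to zero. Hence $\tau_0=0$, a contradiction.
\end{proof}

\begin{theorem}
\label{teo:whitney}
Let $Y\subset S$ be a submanifold and take $p\in Y$. Then $(w_\omega)$ holds along $Y$ at $p$ if and only if $(w_{df})$ does. Every Whitney stratification of $S$ is a strict Thom stratification for $\omega$.
\end{theorem}
\begin{proof}
The first assertion follows from Lemma \ref{lema:nonresonant} and Propositions \ref{pro:limits} and \ref{pro:criterion}, applied to $\omega/f$ and $df/f$.

Consider a Whitney stratification of $S$. The theorem of Parusi\'nski \cite{Par} and Brian\c con, Maisonobe and Merle \cite[Theorem 4.3.2]{Bri-M-M} states that $(w_{df})$ holds along all its strata. Hence so does $(w_\omega)$. By Hironaka's theorem \cite{Hir1}, the multiplicity of $S$ is constant along each stratum. Thus $Z=\Sing(S)$ is a union of strata.
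\end{proof}

\subsection{Milnor Numbers in Higher Dimension}
The blowing-up of the ideal of coefficients of $\omega$ is the closure in $\mathbb P(T^*U)$ of the graph of $q\mapsto[\omega(q)]$. Its exceptional divisor defines an analytic cycle $\mathcal E(\omega)$ of dimension $n-1$ in $\mathbb P(T^*U)$. We define $\mathcal E(df)$ in the same way.

\begin{theorem}
\label{teo:cycles}
For a generalized hypersurface, we have $\mathcal E(\omega)=\mathcal E(df)$.
\end{theorem}
\begin{proof}
Denote by $g\cdot\Gamma$ the divisor of a holomorphic function $g$ on a cycle $\Gamma$, when $g$ does not vanish identically on any component of $\Gamma$. Recall that
$$
g\cdot(h\cdot W)=h\cdot(g\cdot W)
$$
when $g=h=0$ has codimension two in $W$. This is an identity of lengths in two-dimensional local domains; see the first case in the proof of \cite[Theorem 2.4]{Ful}.

Put $\alpha=\omega/f$ and $\beta=df/f$. Over $U\setminus S$, the functions $a,b$ are part of a coordinate system of $W$. Thus Proposition \ref{pro:limits} gives $b\cdot W=W_\alpha$ and $a\cdot W=W_\beta$ as cycles, and hence $a\cdot W_\alpha=b\cdot W_\beta$. By Lemma \ref{lema:pencil}, we also have
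$$
f\cdot W_\alpha=b\cdot(f\cdot W)=a\cdot(f\cdot W)=f\cdot W_\beta.
$$
All these cycles are supported on $a=b=0$. We obtain the following equality in $T^*U$:
\begin{equation}
\label{eq:cycles}
f\cdot W_\alpha-a\cdot W_\alpha=f\cdot W_\beta-b\cdot W_\beta.
\end{equation}

Let $K$ be the inverse image of the blowing-up of $\omega$ in the complement of the zero section of $T^*U$. On $K$ we can write $\omega(q)=u\zeta$, where $u$ is a holomorphic function whose divisor is the inverse image of $\mathcal E(\omega)$. The projection $W_\alpha\cap(\zeta\neq0)\to K$ is an isomorphism over $U\setminus S$. It is proper, because $|a|=|\zeta|/|\alpha|$ and $1/|\alpha|$ is locally bounded on $U$. The pull-back of $u$ is $f/a$. Consequently, outside the zero section, the left-hand side of \eqref{eq:cycles} is the inverse image of $\mathcal E(\omega)$. In the same way, the right-hand side is the inverse image of $\mathcal E(df)$.
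\end{proof}

\begin{remark}
When $n=2$, we have $\mathcal E(\omega)=\mu(\mathcal F)\,[\mathbb P(T^*_0U)]$, and we recover the equality $\mu(\mathcal F)=\mu(S)$ of \cite{Cam-LN-S}. In general, $\mathcal E(df)$ is, up to sign conventions, the projectivized characteristic cycle of the vanishing cycles of $f$; see \cite{Par-P}. Thus the components of $\mathcal E(\omega)$ and their multiplicities are determined by the Euler characteristics of the Milnor fibers of $S$.
\end{remark}

\section{The Isotopy Theorem}
\label{sec:main}
We can now prove the result announced in the Introduction.

\begin{theorem}
\label{teo:main}
Let $\mathcal F$ be a holomorphic foliation of codimension one on a complex manifold, non-dicritical outside a closed discrete set. Then $\Sing(\mathcal F)$ has a Whitney stratification such that $\mathcal F$ is locally topologically trivial along each stratum.

If $\mathcal F$ is a germ of generalized hypersurface, it is locally topologically trivial along the strata of any Whitney stratification of the union of its invariant hypersurfaces.
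\end{theorem}
\begin{proof}
Theorem \ref{teo:existence}, with $X=Z$, gives a strict Thom stratification in the first case. In the second one, the given stratification is a strict Thom stratification by Theorem \ref{teo:whitney}. We conclude by Proposition \ref{pro:isotopy}.
\end{proof}

\subsection{Finiteness of Topological Types}
In the next statement, the zero form counts as one topological type.

\begin{theorem}
\label{teo:finite}
Let $\omega$ be a non-dicritical integrable form on a neighborhood of $0\in\CC^n$, and fix $m,\delta\geq1$. When $\phi:(\CC^m,0)\to(\CC^n,0)$ runs over the polynomial maps of degree at most $\delta$, the germs $\phi^*\omega$ have only finitely many topological types.
\end{theorem}
\begin{proof}
Let $T$ be the vector space of these maps and let $B\subset T$ be a closed ball centered at zero. The map $x\mapsto\phi(\varepsilon x)$ gives the same type as $\phi$, and it belongs to $B$ for small $\varepsilon\neq0$. Hence it suffices to show that, for any irreducible closed analytic set $T'\subset T$, only finitely many types occur in $T'\cap B$. We use induction on $\dim T'$, the case of a point being clear.

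Take a desingularization $\sigma:\widetilde T\to T'$. Define $\Phi(t,x)=\sigma(t)(x)$ on a small connected open neighborhood of $Y=\widetilde T\times\{0\}$ in $\widetilde T\times\CC^m$. The restriction of $\Phi^*\omega$ to the slice over $t$ is $\sigma(t)^*\omega$. If $\Phi^*\omega\equiv0$, there is only one type. Otherwise, $\Phi^*\omega$ is non-dicritical by Remark \ref{rk:pullback}, and $Y$ is invariant because $\Phi$ is constant on it.

Apply Theorem \ref{teo:existence} with $X=Y\cup Z(\Phi^*\omega)$ and $A=Y$. One of the strata is $Y\setminus Y'$, where $Y'$ is a nowhere dense closed analytic subset of $Y$. By Proposition \ref{pro:isotopy}, the topological type of the slice is locally constant along this stratum, hence constant. The remaining maps belong to $\sigma(Y')$. This is a closed analytic set of smaller dimension, and only finitely many of its irreducible components meet $B$. We conclude by induction.
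\end{proof}

For $\delta=1$, the theorem applies to all the linear sections of a non-dicritical foliation through a point. For $n=1$ and $\omega=dz$, it concerns the levels of polynomial functions, which is the case considered by Fukuda \cite{Fuk}.

\subsection{Two Examples}
The first example shows that Theorem \ref{teo:main} is false if we allow a curve of dicritical points.

\begin{example}
\label{ex:dicritical}
Consider the foliation of $\CC^3$ given by
$$
\omega=x^3\,d(t+y^2/x^2)=x^3dt-2y^2dx+2xy\,dy.
$$
Its singular locus $Z$ is the $t$-axis. We show that it is not topologically trivial along $Z$ at any point. By invariance under translations in $t$, it is enough to consider the origin.

The leaf $L=(y^2+tx^2=0)\setminus Z$ has the parameterization $(t,x,y)=(-v^2,x,xv)$, with $x\neq0$. If $H:Q\times\Sigma\to U$ were a trivialization, then $L\cap U$, being a union of leaves of $\omega|_U$, would have the form $H(Q\times L_0)$. The germs of the pair $(\CC^3,L)$ at the points of $Z$ near the origin would then be homeomorphic.

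Now, the neighborhoods $|t|<\varepsilon^2$, $|x|<\varepsilon$, $|y|<\varepsilon^2$ of the origin meet $L$ in the connected sets $|v|<\varepsilon$, $0<|x|<\varepsilon$. On the other hand, for $t_0\neq0$, every small neighborhood of $(t_0,0,0)$ meets $L$ in a disconnected set, since $v$ may be close to either square root of $-t_0$. This is a contradiction.
\end{example}

The second example shows that Theorem \ref{teo:whitney} needs the absence of saddle-nodes.

\begin{example}
Let $\omega$ be the pull-back of Euler's saddle-node $x^2dv-(v-x)dx$ by $v=y^2+x(1+t)$, that is,
$$
\omega=x^3dt+(x^2(1+t)-y^2-xt)\,dx+2x^2y\,dy.
$$
It is non-dicritical by Remark \ref{rk:pullback}, and $Z$ is the $t$-axis. The only convergent invariant branch of Euler's equation is $x=0$. Hence any arc through the origin that is tangent to $\omega$ lies in $x=0$, and $S=(x=0)$ is the only invariant surface.

The sets $S\setminus Z$ and $Z$ form a Whitney stratification of $S$. Nevertheless, we have $\omega=x^3dt$ at the points of the curve $y=0$, $t=x/(1-x)$. Thus $(w_\omega)$ fails along $Z$ at the origin.
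\end{example}

We do not know a characterization of the dicritical foliations that admit a trivializing stratification.

\section{Appendix}
We give here the two facts on vector fields used in Proposition \ref{pro:isotopy}. The method is due to Verdier \cite[Section 4]{Ver}. We include the proofs because our fields must also be tangent to the foliation.

Fix a strict Thom stratification of $X$ for $\omega$, and count $M\setminus X$ as one more stratum. For $q\in X$, let $\mathcal D_q$ be the tangent space to the stratum through $q$. For $q\notin X$, put $\mathcal D_q=\ker\omega(q)$.

A map $v$ from an open subset of $M$ to a real vector space is \emph{rugose} if it is $C^\infty$ on each stratum and each point of a stratum $Y$ has a neighborhood where
$$
|v(q)-v(y)|\leq C|q-y|,\qquad\text{for all }q\text{ and all }y\in Y.
$$
Rugose maps are continuous, and a $C^\infty$ function of finitely many rugose maps is rugose. A real vector field $v$ is \emph{admissible} if it is rugose and $v(q)\in\mathcal D_q$ for all $q$.

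\begin{lemma}
\label{lema:lift}
Let $Y\subset X$ be a stratum of dimension $d$. Take adapted coordinates at $p\in Y$ and a vector $e\in\CC^d\times\{0\}$. There is an admissible vector field $v$ near $p$ such that $dt(v)=e$ and $|v-e|\leq C|x|$.
\end{lemma}
\begin{proof}
We use descending induction on $d$. Take a small neighborhood $U$ of $p$ such that $U\setminus Y$ meets only strata of dimension greater than $d$. For $q\in U\setminus Y$, every vector of $\mathcal D_q$ is the value of an admissible field defined near $q$. This is clear if $q\notin X$, and it follows from the induction hypothesis if $q\in X$.

Let $P_q:\CC^d\times\{0\}\to\mathcal D_q$ be the orthogonal projection. By \eqref{eq:w} and \eqref{eq:verdier}, its distance to the inclusion is at most $C_0|x(q)|$. We may assume that $C_0|x|\leq1/2$ on $U$. Then $dt\circ P_q$ is invertible, and the vector $e_q=P_q(dt\circ P_q)^{-1}e$ satisfies
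$$
e_q\in\mathcal D_q,\qquad dt(e_q)=e,\qquad|e_q-e|\leq2C_0|e|\,|x(q)|.
$$
Choose admissible fields $w_0,w_1,\ldots,w_{2d}$ near $q$ such that $w_0(q)=e_q$ and the vectors $dt(w_j(q))$, for $j\geq1$, form a real basis of $\CC^d$. There are unique real functions $c_j$ near $q$ such that
$$
v_q=w_0+\sum_{j=1}^{2d}c_jw_j
$$
satisfies $dt(v_q)=e$. They are rugose and they vanish at $q$. By continuity, we have $|v_q-e|<C|x|$ near $q$, where $C=2C_0|e|+1$ does not depend on $q$.

We glue the fields $v_q$ with a $C^\infty$ partition of unity on $U\setminus Y$. The result is an admissible field $v$ with $dt(v)=e$ and $|v-e|\leq C|x|$. We extend it by $v=e$ on $Y$. The last inequality shows that it is also rugose along $Y$.
\end{proof}

\begin{lemma}
\label{lema:flow}
An admissible vector field has a continuous local flow, which preserves the strata.
\end{lemma}
\begin{proof}
The field is $C^\infty$ on each stratum $Y$ and tangent to it. Hence, through any $p\in Y$, it has a trajectory $y(s)$ that lies in $Y$ for small $|s|$. If $q(s)$ is another trajectory with $q(0)=p$, rugosity gives
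$$
|q'(s)-y'(s)|\leq C|q(s)-y(s)|
$$
for small $|s|$. By Gronwall's inequality, $q(s)=y(s)$. Thus the trajectories are unique, and the set of times that a trajectory spends in a given stratum is open. By connectedness, each trajectory stays in one stratum. Finally, a continuous vector field with unique trajectories has a continuous flow, defined on an open set \cite[Chapter V, Theorem 2.1]{Har}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aro-H-V} J. M. Aroca, H. Hironaka, J. L. Vicente, \emph{Complex Analytic Desingularization}. Springer, Tokyo, 2018.
\bibitem{Bri-M-M} J. Brian\c con, Ph. Maisonobe, M. Merle, \emph{Localisation de syst\`emes diff\'erentiels, stratifications de Whitney et condition de Thom}. Invent. Math. 117 (1994), 531--550.
\bibitem{Cam-LN-S} C. Camacho, A. Lins Neto, P. Sad, \emph{Topological invariants and equidesingularization for holomorphic vector fields}. J. Differential Geom. 20 (1984), 143--174.
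\bibitem{Can-Co} F. Cano, N. Corral, \emph{Logarithmic models for non-dicritical foliations}. arXiv:2005.11351.
\bibitem{Can-M} F. Cano, J.-F. Mattei, \emph{Hypersurfaces int\'egrales des feuilletages holomorphes}. Ann. Inst. Fourier 42 (1992), 49--72.
\bibitem{Can-M-RV} F. Cano, J.-F. Mattei, M. Ravara-Vago, \emph{Invariant hypersurfaces and nodal components of foliations}. arXiv:1908.08324.
\bibitem{Can-RV-S} F. Cano, M. Ravara-Vago, M. Soares, \emph{Local Brunella's alternative I. RICH foliations}. Int. Math. Res. Not. (2015), 2525--2575.
\bibitem{Fer-M} P. Fern\'andez-S\'anchez, J. Mozo-Fern\'andez, \emph{On generalized surfaces in $(\CC^3,0)$}. Ast\'erisque 323 (2009), 261--268.
\bibitem{Fuk} T. Fukuda, \emph{Types topologiques des polyn\^omes}. Publ. Math. IH\'ES 46 (1976), 87--106.
\bibitem{Ful} W. Fulton, \emph{Intersection Theory}. Second edition, Springer, 1998.
\bibitem{Gin} V. Ginsburg, \emph{Characteristic varieties and vanishing cycles}. Invent. Math. 84 (1986), 327--402.
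\bibitem{Har} P. Hartman, \emph{Ordinary Differential Equations}. Wiley, 1964.
\bibitem{Hen-M-S} J.-P. Henry, M. Merle, C. Sabbah, \emph{Sur la condition de Thom stricte pour un morphisme analytique complexe}. Ann. Sci. \'Ecole Norm. Sup. 17 (1984), 227--268.
\bibitem{Hir1} H. Hironaka, \emph{Normal cones in analytic Whitney stratifications}. Publ. Math. IH\'ES 36 (1969), 127--138.
\bibitem{Hir2} H. Hironaka, \emph{Stratification and flatness}. In: Real and Complex Singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977, 199--265.
\bibitem{Kab} A. Kabila, \emph{Formes int\'egrables \`a singularit\'es lisses}. Th\`ese, Universit\'e de Dijon, 1983.
\bibitem{Kup} I. Kupka, \emph{The singularities of integrable structurally stable Pfaffian forms}. Proc. Nat. Acad. Sci. U.S.A. 52 (1964), 1431--1432.
\bibitem{Lej-T} M. Lejeune-Jalabert, B. Teissier, \emph{Cl\^oture int\'egrale des id\'eaux et \'equisingularit\'e}. Ann. Fac. Sci. Toulouse Math. 17 (2008), 781--859.
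\bibitem{Mat} J.-F. Mattei, \emph{Modules de feuilletages holomorphes singuliers. I. \'Equisingularit\'e}. Invent. Math. 103 (1991), 297--325.
\bibitem{Par} A. Parusi\'nski, \emph{Limits of tangent spaces to fibres and the $w_f$ condition}. Duke Math. J. 72 (1993), 99--108.
\bibitem{Par-P} A. Parusi\'nski, P. Pragacz, \emph{Characteristic classes of hypersurfaces and characteristic cycles}. J. Algebraic Geom. 10 (2001), 63--79.
\bibitem{Tei} B. Teissier, \emph{Vari\'et\'es polaires II. Multiplicit\'es polaires, sections planes, et conditions de Whitney}. Lecture Notes in Math. 961, Springer, 1982, 314--491.
\bibitem{Tho} R. Thom, \emph{Ensembles et morphismes stratifi\'es}. Bull. Amer. Math. Soc. 75 (1969), 240--284.
\bibitem{Ver} J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}. Invent. Math. 36 (1976), 295--312.
\bibitem{Whi} H. Whitney, \emph{Tangents to an analytic variety}. Ann. of Math. 81 (1965), 496--549.
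\bibitem{Yos} J. Yoshizaki, \emph{On the structure of the singular set of a complex analytic foliation}. Hokkaido University Preprint Series in Mathematics 307 (1995).
\end{thebibliography}
\end{document}
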